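\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem*}{Problem}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}_C}
\newcommand{\SU}{\mathcal{SU}_C}
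\newcommand{\eps}{\varepsilon}

\title[Linear bounds for very ampleness of theta bundles]{Linear bounds for very ampleness of theta bundles and irreducibility of theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Popa conjectured that the $k$-th multiple of the theta divisor on the moduli space of semistable bundles of rank $r$ and degree zero on a curve is very ample for $k\geq 2r+1$. The bound of Esteves and Popa is quadratic in $r$ and separates tangent vectors only at stable points. We prove very ampleness, singular points included, at a level linear in the rank: on a curve of genus $g$, every $k>(1+\sqrt{g+1})\,r$ suffices. In genus two, and in every genus for ranks up to seven, we obtain exactly the conjectured bound. We also give a bound of order $r^{3/2}$ that does not depend on the genus. The proofs rest on an effective irreducibility theorem for the theta divisor of a stable bundle.
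\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\geq2$ with canonical bundle $K$. Denote by $\U(r)$ the moduli space of semistable bundles of rank $r$ and degree zero on $C$, and by $\SU(r)$ the subvariety of bundles with trivial determinant. A line bundle $L$ of degree $g-1$ defines the ample \emph{theta divisor}
\[
\Theta=\{[E]\in\U(r)\mid H^0(E\otimes L)\neq0\}.
\]
The restriction $\cL$ of $\cO(\Theta)$ to $\SU(r)$ generates the Picard group of $\SU(r)$ \cite{DN}. For $r=1$, the space $\U(r)$ is the Jacobian, and $3\Theta$ is very ample by the theorem of Lefschetz.

It is natural to ask which multiple of $\Theta$ embeds $\U(r)$ in higher rank. Popa conjectured that $|k\Theta|$ is base point free for $k\geq r+1$ and very ample for $k\geq2r+1$ \cite[Conjecture 7.20(a)]{Psurvey}. For base point freeness, bounds quadratic in $r$ were found by Popa \cite{P} and by Popa and Roth \cite{PR}, following the work of Faltings \cite{F} and Le Potier \cite{LP}. The conjectured bound was recently proved in \cite{Lin}.

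Less is known about very ampleness. Optimal results exist for $\SU(2)$ \cite{BV,vGI}. In arbitrary rank, Esteves \cite{E} and Esteves and Popa \cite{EP} studied the separation of points, and of tangent vectors at stable points. The best of their bounds is quadratic in the rank; for $\SU(r)$ it is $k\geq r^2+r$. At a strictly semistable point, the moduli space is modelled on a ring of matrix invariants, and its Zariski tangent space can be much larger than its dimension.

We prove a bound that is linear in the rank and holds at all points. The constant in it is the following.

\begin{defn}
A real number $c\geq1$ is \emph{admissible} for the rank $r$ if either $g=2$ or
\[
c\geq\min\Bigl\{\sqrt{g+1},\ \sqrt{2r-1},\ \frac{r-3}{4}\Bigr\}.
\]
\end{defn}

A number admissible for $r$ is admissible for all smaller ranks.

\begin{thm}[Propositions \ref{points} and \ref{tangents}]\label{main}
Let $c$ be admissible for $r$. Then
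\begin{enumerate}[label=\textup{(}\textit{\alph*}\textup{)}]
\item the line bundle $\cO(k\Theta)$ is very ample on $\U(r)$ for $k>(1+c)r$;
\item the line bundle $\cL^k$ is very ample on $\SU(r)$ for $k\geq\lfloor(1+c)r\rfloor$.
\end{enumerate}
\end{thm}

\begin{cor}\label{conj}
Popa's very ampleness conjecture holds in every rank for curves of genus two, and for every curve in ranks $r\leq7$. For arbitrary $g$ and $r$, the map defined by $|k\Theta|$, $k\geq2r+1$, is an immersion at every point whose stable factors have rank at most seven.
\end{cor}

Thus the linear growth predicted by the conjecture holds on every curve. For $g\geq3$ and $r\geq8$, our constant is larger than the conjectured constant $2$, and we do not prove the full conjecture in that range. Table \ref{table} lists the bounds.

The main step concerns a single stable bundle $E$ of degree zero. If $G$ is a bundle of slope $1-g$, then $\chi(G,E)=0$, so the condition $\Hom(G,E)\neq0$ is the vanishing of a determinant.

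\begin{thm}[Theorem \ref{irr}]
Let $E$ be stable of rank $r$ and degree zero, let $c$ be admissible for $r$, and let $n\geq\lfloor(1+c)r\rfloor$. In the stack of bundles $G$ of rank $n$ and slope $1-g$, the condition $\Hom(G,E)\neq0$ defines a reduced irreducible divisor. This divisor determines $E$ among the stable bundles of degree zero and rank at most $r$.
\end{thm}

As in \cite{LP,P,PR}, we stratify the maps $G\to E$ by their images. Irreducibility follows once the strata of positive defect are shown to have codimension at least two; Pokidkin \cite{Pok} uses this scheme for determinants on row-generated spaces of matrices. For matrix pencils, an analogous irreducibility theorem with an exponential bound is due to Helton, Klep, and Vol\v{c}i\v{c} \cite{HKV}. The difficulty here is that the Quot schemes of $E$ can have dimension quadratic in $r$. We show that the excess over a linear bound comes from repeated stable factors of elementary modifications of $E$, and that these factors impose many conditions on $G$.

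To separate tangent vectors, we differentiate the logarithm of the theta function along a tangent vector and regard the result as a function of $G$. We extract its leading polar coefficients, one stable factor at a time, in the order of decreasing rank. The last coefficient is nonzero by a positivity argument. This final step plays the role that Razmyslov's argument \cite{Raz} plays for matrix invariants.

Section \ref{sec:inc} computes the dimensions of two incidence stacks, and Section \ref{sec:irr} contains the irreducibility theorem. Points are separated in Section \ref{sec:pts} and tangent vectors in Section \ref{sec:tan}.

\begin{table}[htbp]
\caption{Levels $k$ at which very ampleness is proved}\label{table}
\begin{tabular}{@{}lll@{}}
\toprule
Case & $\cO(k\Theta)$ on $\U(r)$ & $\cL^k$ on $\SU(r)$\\
\midrule
$g=2$ or $r\leq7$ & $k\geq2r+1$ & $k\geq2r$\\
any $g$ and $r$ & $k>(1+\sqrt{g+1})\,r$ & $k\geq\lfloor(1+\sqrt{g+1})\,r\rfloor$\\
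any $g$ and $r$ & $k>(1+\sqrt{2r-1})\,r$ & $k\geq\lfloor(1+\sqrt{2r-1})\,r\rfloor$\\
\bottomrule
\end{tabular}
\end{table}

\section{Incidence stacks}\label{sec:inc}

We write $\hom=\dim\Hom$. A map of bundles is \emph{injective} if it is injective as a map of sheaves. The stack of bundles of given rank and degree is smooth and irreducible, and so is every fibre of its determinant map to the Picard variety.

Denote by $\cB_n$ the stack of bundles of rank $n$ and degree $n(1-g)$, and by $\cB_{n,\Lambda}$ the substack of bundles with determinant isomorphic to $\Lambda$. Their dimensions are $n^2(g-1)$ and $n^2(g-1)-g$. The letter $\cB$ stands for either of them. By the Riemann--Roch theorem, every $G\in\cB$ and every coherent sheaf $V$ satisfy
\begin{equation}\label{chi}
\chi(G,V)=n\deg V.
\end{equation}

\begin{lem}\label{pairs}
Let $\mathcal N$ be the stack of bundles of rank $n$ with fixed degree or with fixed determinant. Let $V$ be a bundle with $\rk V\leq n$, the inequality being strict if the determinant is fixed. Then the pairs $(G,s)$, where $G\in\mathcal N$ and $s\colon G\to V$ is generically surjective, form a stack that is empty or smooth of pure dimension $\dim\mathcal N+\chi(G,V)$. The same holds for injective maps $V\to G$, with $\chi(V,G)$ in place of $\chi(G,V)$.
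\end{lem}
\begin{proof}
On a small smooth chart $Y$ of $\mathcal N$, the complex $R\Hom(G,V)$ is represented by a matrix $M(y)\colon\CC^a\to\CC^b$ with $a-b=\chi(G,V)$. The pairs are given by the $b$ equations $M(y)s=0$ in $Y\times\CC^a$. These equations have independent differentials at $(G,s)$ if composition with $s$ maps the first-order deformations of $G$ onto $\Ext^1(G,V)$.

The deformations form $H^1(\mathcal End\,G)$, or $H^1(\mathcal End_0\,G)$ if the determinant is fixed. The map $\mathcal End\,G\to\mathcal Hom(G,V)$ is generically surjective. If $\ker s\neq0$, so is its restriction to the traceless endomorphisms, because the trace can be corrected by a map to $\ker s$. On a curve, a generically surjective map of sheaves is surjective on $H^1$. This proves the first statement, and the second follows by dualizing.
\end{proof}

\begin{defn}
Let $X$ be a bundle of degree zero and rank $\rho<n$. A \emph{triple over} $X$ consists of a bundle $G\in\cB$, a surjective map $s\colon G\to X$, and an injective map $t\colon X\to G\otimes K$. Its \emph{Higgs field} is $\varphi=st\in\Hom(X,X\otimes K)$. We denote by $\cW(X)$ the stack of triples whose Higgs field is injective.
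\end{defn}

Injective Higgs fields form a dense open subset of $\Hom(X,X\otimes K)$, since multiplication by a nonzero holomorphic differential is one of them.

\begin{lem}\label{triples}
Let $X$ be as above.
\begin{enumerate}[label=\textup{(}\textit{\alph*}\textup{)}]
\item The stack $\cW(X)$ is irreducible, and every injective Higgs field comes from a point of $\cW(X)$.
\item Suppose that $n\geq2\rho$, and that $n>2\rho$ if the determinant is fixed. Then the triples with any given Higgs field form a stack of dimension at most $\dim\cB-\rho^2(g-1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Regard $t$ and $\varphi$ as maps from $X'=X\otimes K^{-1}$ to $G$ and to $X$. The bundle $N=\ker s$ has rank $n-\rho$ and fixed degree or determinant. It varies in an irreducible stack $\mathcal N$ with
\[
\dim\mathcal N=\dim\cB-(2n\rho-\rho^2)(g-1).
\]

(\textit{a}) If $\varphi$ is injective, then $G/t(X')$ is an extension of the torsion sheaf $\coker\varphi$ by $N$. Conversely, the pullback of any such extension along $X\to\coker\varphi$ is a triple with Higgs field $\varphi$. The space $\Ext^1(\coker\varphi,N)$ has constant dimension, and $\Hom(\coker\varphi,N)=0$. Hence $\cW(X)$ is a vector bundle over the product of $\mathcal N$ and the variety of injective Higgs fields.

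(\textit{b}) Fix $\varphi$. The map $t$ restricts to an injective map $\ker\varphi\to N$. By Lemma \ref{pairs}, the bundles $N$ with such a map form a stack of dimension $\dim\mathcal N+\chi(\ker\varphi,N)$.

Consider two triples with the same $N$ and the same restriction of $t$. Their Baer difference is an extension of $X$ by $N$ with a splitting over $\varphi(X')$, that is, an extension of $\coker\varphi$ by $N$. The stack of these extensions has dimension $-\chi(\coker\varphi,N)$. The total dimension is therefore at most
\[
\dim\mathcal N+\chi(X',N)-\chi(X,N)=\dim\mathcal N+(2g-2)\rho(n-\rho)=\dim\cB-\rho^2(g-1).\qedhere
\]
\end{proof}

\section{Irreducibility of theta divisors}\label{sec:irr}

\begin{defn}
Given $c\geq1$, the stack $\cB$ is \emph{large} for the rank $r$ if either $\cB=\cB_n$ with $n\geq\lfloor(1+c)r\rfloor$, or $\cB=\cB_{n,\Lambda}$ with $n>(1+c)r$.
\end{defn}

In this section, $E$ is a stable bundle of rank $r$ and degree zero, the number $c$ is admissible for $r$, and $\cB$ is large for $r$. In particular, $n\geq2r$, and $n>2r$ if the determinant is fixed. The \emph{defect} of a proper nonzero subbundle $A\subset E$ is the positive integer $\delta=-\deg A$.

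\begin{lem}\label{modif}
Let $Q$ be a bundle of degree $\delta$ whose quotient bundles all have nonnegative degree, and let $x_1,\dots,x_\delta\in C$ be distinct points. Then $Q$ has a semistable subsheaf $Q^-$ of degree zero with $Q/Q^-\cong\bigoplus_i\CC_{x_i}$.
\end{lem}
\begin{proof}
If $\delta=0$, then $Q$ is semistable. Let $\delta>0$, and let $Q_+$ be the first term of the Harder--Narasimhan filtration of $Q$. It is semistable of positive slope. A quotient bundle of $Q$ of degree zero is semistable, so $Q_+$ maps to it by zero.

Choose a map $Q\to\CC_{x_\delta}$ that is nonzero on $Q_+$, and let $Q_1$ be its kernel. Then $Q=Q_1+Q_+$. Every quotient bundle $R_1$ of $Q_1$ is the image of $Q_1$ in a quotient bundle $R$ of $Q$, and $R/R_1$ has length at most one. If $\deg R>0$, then $\deg R_1\geq0$. If $\deg R=0$, then $R_1=R$. So $Q_1$ satisfies the hypothesis, and we conclude by induction on $\delta$.
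\end{proof}

\begin{prop}\label{codim}
The bundles $G\in\cB$ that admit a nonzero nonsurjective map $G\to E$ form a locus of codimension at least two. So do the bundles that admit a nonzero noninjective map $E\to G\otimes K$.
\end{prop}
\begin{proof}
The second statement is the first one for the bundles $E^*$ and $G^*\otimes K^{-1}$. We prove the first statement for each value of the rank and degree of the image. Only finitely many values occur on an open substack of finite type.

The subsheaves of $E$ of finite colength $\ell\geq1$ depend on $r\ell$ parameters. Maps onto them can be rescaled. By Lemma \ref{pairs} and \eqref{chi}, the bundles that map onto such a subsheaf form a locus of dimension at most $\dim\cB+r\ell-n\ell-1\leq\dim\cB-2$.

It remains to consider the stack of $(A,G,s)$, where $A\subset E$ is a proper nonzero subbundle of given rank and defect $\delta$, and $s\colon G\to A$ is generically surjective. Suppose that an irreducible component $\mathcal Z$ of this stack has image of codimension at most one in $\cB$. Let $T$ be the closure of the image of $\mathcal Z$ in the scheme of subbundles of $E$. The component $\mathcal Z$ is invariant under rescaling $s$, so Lemma \ref{pairs} gives
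\[
\dim\cB-1\leq\dim\mathcal Z-1\leq\dim T+\dim\cB-n\delta-1.
\]
The tangent space to the Quot scheme at $A$ is $\Hom(A,Q)$, where $Q=E/A$. Hence
\begin{equation}\label{lower}
n\delta\leq\dim T\leq\hom(A,Q)\qquad\text{for }A\in T.
\end{equation}

We now bound $\hom(A,Q)$ from above. Fix distinct points $x_1,\dots,x_\delta,y_1,\dots,y_\delta$. Lemma \ref{modif} applies to $Q$ and to $A^*$, which are quotients of $E$ and $E^*$. It gives semistable bundles $Q^-\subset Q$ and $A^+\supset A$ of degree zero, with $Q/Q^-\cong\bigoplus\CC_{x_i}$ and $A^+/A\cong\bigoplus\CC_{y_i}$. We have $\hom(A,Q/Q^-)=\delta\rk A$ and $\dim\Ext^1(A^+/A,Q^-)=\delta\rk Q$. Therefore
\begin{equation}\label{upper}
\hom(A,Q)\leq r\delta+\hom(A^+,Q^-)\leq r\delta+\sum_S\hom(A^+,S),
\end{equation}
where $S$ runs over the Jordan--H\"older factors of $Q^-$, counted with multiplicity.

These choices can be made over an algebraic closure of $\CC(T)$. After replacing $T$ by an irreducible variety \'etale over it, we may assume that $A^+$, $Q^-$, and the factors $S$ form families over $T$, and that the numbers $\hom(A^+,S)$ are constant. The part of $\mathcal Z$ over the image of the new $T$ is dense in $\mathcal Z$.

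Fix one factor $S$. Put $\sigma=\rk S$ and $\mu=\hom(A^+,S)$, and let $d$ be the dimension of the image of $T$ in $\U(\sigma)$ under the map defined by $S$. We claim that
\begin{equation}\label{mu}
\mu^2\leq d+1.
\end{equation}
We may assume $\mu>0$. The bundle $S$ is a simple object of the abelian category of semistable bundles of degree zero, so the evaluation map $A^+\to S^{\oplus\mu}$ is surjective. Hence a general bundle in the image of $\mathcal Z$ has a generically surjective map to $S^{\oplus\mu}$ for some member $S$ of the family. For fixed $S$, the pairs $(G,\,G\to S^{\oplus\mu})$ of this kind form a stack of dimension $\dim\cB$ by Lemma \ref{pairs}. The group $\mathrm{GL}_\mu$ acts freely on its fibres over $\cB$. The image of $\mathcal Z$ thus has dimension at most $d+\dim\cB-\mu^2$, which proves \eqref{mu}.

There are two bounds for $d$. The first is $d\leq\dim\U(\sigma)=\sigma^2(g-1)+1$. For the second, let $E^-\subset E$ be the preimage of $Q^-$, and put $E'=E^-+A^+\subset E(\sum y_i)$. The bundle $E'$ is an extension of $Q^-$ by $A^+$. So it is semistable, and $S$ is one of its finitely many stable factors. It is determined by a hyperplane in each $E_{x_i}$ and a line in each $E_{y_i}$, whence $d\leq2\delta(r-1)$. By \eqref{mu},
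\[
\mu^2\leq\sigma^2(g-1)+2\leq(g+1)\sigma^2,\qquad
\mu^2\leq2\delta(r-1)+1\leq(2r-1)\delta^2 .
\]
For $g=2$, the first inequality reads $\mu^2\leq\sigma^2+2<(\sigma+1)^2$, so $\mu\leq\sigma$.

Suppose that $g=2$, or $c\geq\sqrt{g+1}$, or $c\geq\sqrt{2r-1}$. Then $\mu\leq c\delta\sigma$ for every factor $S$. Since $\rk Q\leq r-1$, inequalities \eqref{lower} and \eqref{upper} give
\[
n\leq r+c(r-1)\leq(1+c)r-1<\lfloor(1+c)r\rfloor,
\]
a contradiction.

In the remaining case, $c\geq\max\{1,(r-3)/4\}$. Then $n\geq2r>r^2/4$ if $r\leq7$, and $n\geq\lfloor r(r+1)/4\rfloor>r^2/4$ if $r\geq8$. By the theorem of Popa and Roth \cite{PR}, the Quot scheme of quotients of $E$ of rank $q$ and degree $\delta$ has dimension at most $q(r-q)+r(\delta-\delta_q)$, where $\delta_q$ is the least degree of a quotient of rank $q$. Here $\delta_q\geq1$ by stability. Thus $\dim T\leq r^2/4+r(\delta-1)<n\delta$, contrary to \eqref{lower}.
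\end{proof}

Locally on $\cB$, the complex $R\Hom(G,E)$ is represented by a square matrix. Its determinant defines a closed substack $\Theta_E\subset\cB$ supported on $\{G\mid\Hom(G,E)\neq0\}$.

\begin{thm}\label{irr}
The substack $\Theta_E$ is a reduced irreducible divisor in $\cB$. Moreover,
\begin{enumerate}[label=\textup{(}\textit{\alph*}\textup{)}]
\item a general $G\in\Theta_E$ has $\hom(G,E)=1$ and belongs to a triple in $\cW(E)$;
\item if $F$ is a stable bundle of degree zero and rank at most $r$ with $\Theta_F=\Theta_E$, then $F\cong E$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{pairs}, the pairs $(G,s)$ with $s\colon G\to E$ surjective form a stack of dimension $\dim\cB$. Its nonempty fibres over $\cB$ have dimension $\hom(G,E)\geq1$. Together with Proposition \ref{codim}, this shows that $\Theta_E\neq\cB$. The locus $\Theta_E$ contains the image of $\cW(E)$, so it is nonempty and has pure codimension one.

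Let $D$ be a component of $\Theta_E$, and let $G\in D$ be general. By Proposition \ref{codim}, every nonzero $s\colon G\to E$ is surjective, and every nonzero $t\colon E\to G\otimes K$ is injective. The dimension count above gives $\hom(G,E)=1$. By \eqref{chi} and Serre duality, $\hom(E,G\otimes K)=1$ as well. Hence the triples over the general points of $D$ form a stack of dimension $\dim\cB+1$.

Since $\hom(E,E\otimes K)=r^2(g-1)+1$, the noninjective Higgs fields form a set of dimension at most $r^2(g-1)$. By Lemma \ref{triples}(\textit{b}), the triples with such Higgs fields form a stack of dimension at most $\dim\cB$. So a general point of $D$ lies in the image of $\cW(E)$. This image is irreducible, is contained in $\Theta_E$, and does not depend on $D$. This proves irreducibility and (\textit{a}).

At a general $G\in\Theta_E$, the differential of the equation of $\Theta_E$ sends a deformation $\xi\in\Ext^1(G,G)$ to the Serre pairing of $s\xi$ with $t$, up to a nonzero factor. It is therefore represented by $ts\in\Hom(G,G\otimes K)$, taken modulo $H^0(K)\cdot\mathrm{id}$ if the determinant is fixed. The map $ts$ has rank $r$, and $0<r<n$. So the differential is nonzero, and $\Theta_E$ is reduced.

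In (\textit{b}), all of the above applies to $F$ too. Comparing the conormal vectors at a general point, we get $ts=\lambda t's'+\omega\cdot\mathrm{id}$, where $(G,s',t')\in\cW(F)$, $\lambda\neq0$, and $\omega\in H^0(K)$. If the determinant is not fixed, then $\omega=0$. If it is fixed, then $ts-\lambda t's'$ has rank at most $2r<n$, and again $\omega=0$. Thus $E\cong G/\ker(ts)=G/\ker(t's')\cong F$.
\end{proof}

\section{Separation of points}\label{sec:pts}

From here on, $(\cM,\cA,\cB)$ is one of
\[
\bigl(\U(r),\ \cO(k\Theta),\ \cB_{k,L^{-k}}\bigr),\qquad\bigl(\SU(r),\ \cL^k,\ \cB_k\bigr).
\]
We assume that $\cB$ is large for $r$, which is the condition on $k$ in Theorem \ref{main}. Of the number $c$, we use only that it is admissible for the ranks of the stable factors of the bundles under consideration.

We recall the standard construction of theta functions \cite{DN,LP}. Let $Y\to\cB$ be a smooth chart, with bundles $G_y$. The determinant of $R\Hom(G_y,E)$ descends to a section $\theta$ of a line bundle on $\U(r)\times Y$. In any family of semistable bundles $E$, the section $\theta$ is locally, up to a unit, the determinant of a square matrix representing $R\Hom(G_y,E)$. The restriction of the line bundle to each $\cM\times\{y\}$ is isomorphic to $\cA$. By the seesaw theorem, locally on $Y$ we can write
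\begin{equation}\label{seesaw}
\theta|_{\cM\times Y}=\sum_j f_j\otimes h_j,\qquad f_j\in H^0(\cM,\cA),\quad h_j\in\cO(Y).
\end{equation}

\begin{prop}\label{points}
The linear system $|\cA|$ has no base points and defines an injective morphism.
\end{prop}
\begin{proof}
Represent a point of $\cM$ by a polystable bundle $E=\bigoplus_iE_i^{\oplus m_i}$ with pairwise nonisomorphic stable $E_i$. By Theorem \ref{irr}, the section $\theta([E],\cdot)$ is not identically zero, so $[E]$ is not a base point. Its divisor is $\sum_im_i\Theta_{E_i}$.

If two points have the same image, then \eqref{seesaw} shows that they give the same divisor on every chart. By Theorem \ref{irr}, nonisomorphic stable bundles give distinct prime divisors. So the two points have the same stable factors with the same multiplicities.
\end{proof}

\section{Separation of tangent vectors}\label{sec:tan}

Let $E=\bigoplus_{i=1}^lE_i\otimes\CC^{m_i}$ be a polystable bundle of degree zero and rank at most $r$. Number the pairwise nonisomorphic stable factors so that their ranks satisfy $r_1\geq\dots\geq r_l$.

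Form the quiver with vertices $1,\dots,l$ whose arrows $\alpha\colon i\to j$ correspond to a basis of $\Ext^1(E_i,E_j)$. Represent the basis vectors by smooth $(0,1)$-forms $\omega_\alpha$ with values in $\mathcal Hom(E_i,E_j)$. The group $H=\prod_i\mathrm{GL}_{m_i}$ acts on the representation space $R=\bigoplus_{\alpha\colon i\to j}\Hom(\CC^{m_i},\CC^{m_j})$. For $a\in R$, let $E_a$ be the bundle defined by the operator
\[
\bar\partial_E+\sum_\alpha\omega_\alpha\otimes a_\alpha .
\]
The Kodaira--Spencer map of this family at the origin is an isomorphism, so it is the $H$-equivariant miniversal deformation of $E$.

We use two known facts. By Luna's slice theorem, the completed local ring of the moduli space at $[E]$ is the ring of $H$-invariant formal functions on this deformation space; see \cite{Las}. The ring $\CC[R]^H$ is generated by finitely many traces $\tr w(a)$ of closed paths $w$ \cite{LBP}.

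A Zariski tangent vector at $[E]$ is therefore a linear functional $v$ on $\CC[R]^H$ that vanishes on the constants and on the square of the maximal ideal of the origin. It vanishes in all large degrees, and so it applies to invariant power series. It is determined by the numbers
\[
v(w)=v\bigl(\tr w(a)\bigr),
\]
only finitely many of which are nonzero.

Let $\theta(a,y)$ be the pullback of a local equation of $\theta$ near $([E],y_0)$. We consider the logarithmic derivative
\[
\Phi_v(y)=\frac{v\bigl(\theta(\cdot,y)\bigr)}{\theta(0,y)}.
\]
It is meromorphic in $y$. Multiplying $\theta(a,y)$ by an $H$-invariant unit changes $\Phi_v$ by a holomorphic function.

\begin{thm}\label{pole}
If $v\neq0$, then $\Phi_v$ has a pole on some chart of $\cB$.
\end{thm}

The proof needs two lemmas. Put $X_p=\bigoplus_{i\leq p}E_i\otimes\CC^{m_i}$. For $(G,s,t)\in\cW(X_p)$, denote the components of $s$ and $t$ by
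\[
s_{iq}\colon G\to E_i,\qquad t_{iq}\colon E_i\to G\otimes K\qquad(i\leq p,\ q\leq m_i).
\]
Omitting the components with $i=p$ gives a triple $(G,s',t')$ over $X_{p-1}$. Let $\cW_p\subset\cW(X_p)$ be the open substack on which $\Hom(G,E_j)=0$ for all $j>p$. Let $\cW_p^\circ\subset\cW_p$ be the open substack on which, in addition, $\hom(G,E_p)=m_p$ and $s't'$ is injective. No condition is placed on $\Hom(G,E_i)$ for $i<p$.

\begin{lem}\label{dense}
The substack $\cW_p^\circ$ is dense in $\cW(X_p)$.
\end{lem}
\begin{proof}
By Lemma \ref{triples}(\textit{a}), it suffices to find one point of $\cW_p^\circ$. For $i\leq p$ and $q\leq m_i$ with $(i,q)\neq(1,1)$, let $G_{iq}$ be a general point of $\Theta_{E_i}\subset\cB_{n_i}$, where $n_i=\lfloor(1+c)r_i\rfloor$. The condition $\bigoplus G_{iq}\in\cB$ then prescribes the rank of $G_{11}$, and also its determinant if $\cB$ has fixed determinant. Since $\sum m_in_i\leq\lfloor(1+c)r\rfloor$, the stack of such bundles is large for $r_1$. Let $G_{11}$ be a general point of $\Theta_{E_1}$ in that stack.

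By Theorem \ref{irr}(\textit{a}), each $G_{iq}$ belongs to a triple in $\cW(E_i)$ and has $\hom(G_{iq},E_i)=1$. For $j>i$, we have $r_j\leq r_i$. So $\Theta_{E_j}$ is a prime divisor different from $\Theta_{E_i}$, and $\Hom(G_{iq},E_j)=0$. The direct sum of these triples lies in $\cW_p^\circ$.
\end{proof}

For a $(0,1)$-form $\psi$ with values in $\mathcal Hom(G,E_i)$, write $\langle t_{iq},\psi\rangle=\int_C\tr(t_{iq}\psi)$ for the Serre pairing.

\begin{lem}\label{arc}
For every $(G,s,t)\in\cW(X_p)$, there is a smooth $(0,1)$-form $\beta$ with values in $\mathcal End_0\,G$ such that
\[
s'\beta=0,\qquad\beta t'=0,\qquad\langle t_{pq},s_{pq'}\beta\rangle=\delta_{qq'}.
\]
\end{lem}
\begin{proof}
Choose a coordinate disc on which $\varphi=st$ is invertible, and trivialize $K$ there. Let $e$ be the projector of $X_p$ onto $E_p\otimes\CC^{m_p}$. The endomorphism $1-t\varphi^{-1}s$ is a projector onto $\ker s\neq0$. So there is a function $\lambda$ for which
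\[
Z=t\varphi^{-1}e\,\varphi^{-1}s+\lambda\,(1-t\varphi^{-1}s)
\]
is traceless. We have $sZ=e\varphi^{-1}s$, $Zt=t\varphi^{-1}e$, and $sZt=e$. Hence $s'Z=0$, $Zt'=0$, and $\tr(t_{pq}s_{pq'}Z)=r_p\delta_{qq'}$. Take for $\beta$ the product of $Z$ and a suitably normalized scalar $(0,1)$-form with compact support in the disc.
\end{proof}

We also recall the Schur complement formulas. Let $D$ be a Fredholm operator of index zero. Let $\iota$ parametrize its kernel by $\CC^h$, and let $\pi$ be a map to $\CC^h$ that identifies its cokernel with $\CC^h$. Let $P$ be the inverse of $D$ from its image to a closed complement of the kernel, extended by zero on a complement of the image. For a small operator $B$, the operator $D+B$ is equivalent, holomorphically in $B$, to the direct sum of an invertible operator and the matrix
\begin{equation}\label{schur}
M=\pi B(1+PB)^{-1}\iota .
\end{equation}
If $M$ is invertible, then
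\begin{equation}\label{inverse}
(D+B)^{-1}=(1+PB)^{-1}P+(1+PB)^{-1}\iota\,M^{-1}\pi\,(1+BP)^{-1}.
\end{equation}
We apply these formulas to $\bar\partial$-operators acting from the Sobolev space $W^{1,2}$ to $L^2$.

\begin{proof}[Proof of Theorem \ref{pole}]
Suppose that $v\neq0$ and that $\Phi_v$ is holomorphic on every chart.

\emph{Step 1: reduction.} Let $I$ be the set of vertices visited by closed paths $w$ with $v(w)\neq0$. Let $R_I\subset R$ be the direct summand given by the arrows with both ends in $I$. Composing functions with the projection $R\to R_I$, we obtain from $v$ a tangent vector $v_I$ for the bundle $\bigoplus_{i\in I}E_i\otimes\CC^{m_i}$. We have $v(f)=v_I(f|_{R_I})$, because this holds for traces. On $R_I$, the function $\theta$ is the product of the theta function of this summand and a nonzero function of $y$, up to an invariant unit. Hence $\Phi_{v_I}$ is holomorphic too. So we may assume that $I=\{1,\dots,l\}$.

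\emph{Step 2: the polar coefficients.} For a closed path $w$, let $|w|$ be its length, and let $\nu_i(w)$ be the number of its arrows that end at $i$. Let $(N_1,\dots,N_l)$ be the lexicographically largest vector $(\nu_1(w),\dots,\nu_l(w))$ with $v(w)\neq0$. By Step 1, $N_1\geq1$. Define $\cP_p$ as the set of paths $w$ that start and end at the vertex $1$ and satisfy $v(w)\neq0$ and $\nu_i(w)=N_i$ for all $i\leq p$. These sets are finite and nonempty.

Fix $(G,s,t)\in\cW_p$. For each vertex $i$, define an operator $\Pi_i$ from $(0,1)$-forms with values in $\mathcal Hom(G,E_i)$ to sections of this bundle by
\[
\Pi_i\psi=\sum_{q}\langle t_{iq},\psi\rangle\,s_{iq}\quad(i\leq p),\qquad\qquad\Pi_i=\bar\partial^{-1}\quad(i>p).
\]
For a path $w=\alpha_d\cdots\alpha_1$ in $\cP_p$ with arrows $\alpha_j\colon i_{j-1}\to i_j$, put
\[
T_p(w)=\operatorname{Tr}\bigl(\Pi_{i_d}\omega_{\alpha_d}\cdots\Pi_{i_1}\omega_{\alpha_1}\bigr).
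\]
The operator has finite rank because $i_d=1$. The function
\[
\Psi_p=\sum_{w\in\cP_p}(-1)^{|w|}\,v(w)\,T_p(w)
\]
is continuous on $\cW_p$, since a family of bundles is locally given by a continuous family of $\bar\partial$-operators. We prove by induction on $p$ that $\Psi_p=0$. By Lemma \ref{dense}, it is enough to do so at a point $(G,s,t)\in\cW_p^\circ$.

At such a point, the $s_{pq}$ form a basis of $\Hom(G,E_p)$, and the $t_{pq}$ form a basis of $\Ext^1(G,E_p)^*$. We use these bases to define $\iota$ and $\pi$. Take $\beta$ from Lemma \ref{arc}, and let $G_\eps$ be the bundle defined by $\bar\partial_G-\eps\beta$. It lies in $\cB$ because $\beta$ is traceless. The $\bar\partial$-operator of $\mathcal Hom(G_\eps,E_i)$ is $f\mapsto\bar\partial f+\eps f\beta$. For $i>p$, it stays invertible for small $\eps$. For $i=p$, its matrix \eqref{schur} is $\eps\cdot1+O(\eps^2)$.

\emph{Step 3: the case $p=1$.} Apply \eqref{schur} to the $\bar\partial$-operator of $\mathcal Hom(G_\eps,E_a)$, as a perturbation of that of $\mathcal Hom(G,E)$. Choose $P$ of the form $\bigoplus_iP_i\otimes1$; then $P_i=\Pi_i$ for $i>1$. We obtain an endomorphism of $\CC^{m_1}\otimes\CC^{m_1}$ with the expansion
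\[
M(a,\eps)=M_0(\eps)\otimes1+\sum_uM_u(\eps)\otimes u(a),\qquad M_0(\eps)=\eps\cdot1+O(\eps^2).
\]
Here $u$ runs over the nonempty paths from $1$ to $1$, and the matrices $M_u$ are holomorphic in $\eps$. Call $u$ \emph{primitive} if $\nu_1(u)=1$. For a primitive path $u=\alpha_d\cdots\alpha_1$,
\begin{equation}\label{primitive}
M_u(0)=(-1)^{d-1}\,\pi\,\omega_{\alpha_d}\Pi_{i_{d-1}}\cdots\Pi_{i_1}\omega_{\alpha_1}\,\iota .
\end{equation}

The matrix $M$ represents $R\Hom(G_\eps,E_a)$, and $\det M$ is $H$-invariant. So $\det M$ equals the pullback of $\theta$ up to an invariant unit. The family $G_\eps$ lifts locally to a chart of $\cB$. By our assumption, the function
\[
\frac{v(\det M(\cdot,\eps))}{\det M(0,\eps)}
=\sum_{j\geq1}\frac{(-1)^{j-1}}{j}\sum_{u_1,\dots,u_j}
\tr\bigl(M_0^{-1}M_{u_1}\cdots M_0^{-1}M_{u_j}\bigr)\,v(u_1\cdots u_j)
\]
is holomorphic at $\eps=0$. The formula is obtained by applying $v$ to the series $\log\det=\tr\log$, and the sum is finite.

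A nonzero term has $j\leq\nu_1(u_1\cdots u_j)\leq N_1$, and its pole has order at most $j$. Only the terms with $j=N_1$ contribute to the coefficient of $\eps^{-N_1}$, and in them all the $u_i$ are primitive. Every path in $\cP_1$ is a product of $N_1$ primitive paths in exactly one way. By \eqref{primitive}, the coefficient of $\eps^{-N_1}$ is $-\Psi_1(G,s,t)/N_1$. Hence $\Psi_1=0$.

\emph{Step 4: the induction step.} Let $p>1$. Since $s'\beta=0$ and $\beta t'=0$, the maps $s'$ and $t'$ remain holomorphic for $G_\eps$, with the same Higgs field. For small $\eps\neq0$, the triple $(G_\eps,s',t')$ therefore lies in $\cW_{p-1}$.

Consider the operators $\Pi_i(\eps)$ of this triple. For $i<p$, they do not depend on $\eps$. For $i>p$, they tend to $\Pi_i$. For $i=p$, formula \eqref{inverse} gives $\eps\,\Pi_p(\eps)\to\iota\pi=\Pi_p$. Every path in $\cP_{p-1}$ has $\nu_p(w)\leq N_p$, with equality exactly on $\cP_p$. Consequently,
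\[
\Psi_p(G,s,t)=\lim_{\eps\to0}\eps^{N_p}\,\Psi_{p-1}(G_\eps,s',t')=0 .
\]

\emph{Step 5: positivity.} For $p=l$, we have $\cW_l=\cW(E)$ and $T_l(w)=\tr w(b)$, where $b\in R$ is given by
\[
(b_\alpha)_{qq'}=\langle t_{jq},\omega_\alpha s_{iq'}\rangle\qquad\text{for }\alpha\colon i\to j .
\]
This entry is the Serre pairing of $\omega_\alpha$ with the component $s_{iq'}t_{jq}\in\Hom(E_j,E_i\otimes K)$ of the Higgs field $\varphi$. So $\varphi\mapsto b$ is a linear isomorphism $\Hom(E,E\otimes K)\to R$. By Lemma \ref{triples}(\textit{a}), the points $b$ that occur are dense in $R$. All paths in $\cP_l$ have the same length, and therefore $\Psi_l=0$ is the polynomial identity
\[
\sum_{w\in\cP_l}v(w)\,\tr w=0\qquad\text{in }\CC[R]^H .
\]
The polynomials $\tr w$ have real coefficients, so also $\sum\overline{v(w)}\,\tr w=0$. Applying $v$, we get $\sum_{w\in\cP_l}|v(w)|^2=0$. This is impossible, since $\cP_l$ is nonempty and $v(w)\neq0$ on it.
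\end{proof}

\begin{prop}\label{tangents}
The morphism defined by $|\cA|$ is injective on the Zariski tangent space at every point $[E]\in\cM$.
\end{prop}
\begin{proof}
Let $v\in T_{[E]}\cM\subset T_{[E]}\U(r)$ lie in the kernel of the differential. Choose a section $f_0$ of $\cA$ that does not vanish at $[E]$. Then $v(f/f_0)=0$ for all $f\in H^0(\cM,\cA)$. By \eqref{seesaw}, a local equation of $\theta$ restricts on $\cM\times Y$ to $u\cdot\sum_j(f_j/f_0)h_j$, where $u$ is a unit. Hence $\Phi_v=v(u)/u([E],\cdot)$ is holomorphic on every chart. By Theorem \ref{pole}, $v=0$.
\end{proof}

A morphism from a projective variety that is injective on points and on Zariski tangent spaces is a closed embedding. Propositions \ref{points} and \ref{tangents} therefore prove Theorem \ref{main}. Corollary \ref{conj} is the case $c=1$. Its second statement holds because admissibility was used only for the ranks of the stable factors.

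\section*{Conclusion}

On every curve, theta functions of a level linear in the rank embed $\U(r)$ and $\SU(r)$. The constant $c$ originates in Proposition \ref{codim} alone. The remaining arguments work with $c=1$ whenever the conclusion of that proposition does. A positive answer to the following question would thus complete the proof of Popa's conjecture.

\begin{problem*}
Let $g\geq3$, and let $E$ be a stable bundle of degree zero and rank $r\geq8$. Do the bundles with a nonzero nonsurjective map to $E$ form a locus of codimension at least two in $\cB_n$ for $n\geq2r$, and in $\cB_{n,\Lambda}$ for $n\geq2r+1$?
\end{problem*}

\end{document}
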